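# Incremental Approximate Maximum Flow in Polylogarithmic Update Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We maintain a $(1-\varepsilon)$-approximate maximum $s$–$t$ flow in a capacitated undirected graph under $m$ edge insertions in total time $m\varepsilon^{-3}\log^{O(1)}n$. The flow is explicit, and the algorithm succeeds with high probability against an adaptive adversary. Previous algorithms either lose a superpolylogarithmic factor $n^{o(1)}$ per update, or reach polylogarithmic update time only for dense graphs or small flow values.

## 1. Introduction

An undirected graph on $n$ vertices, with fixed terminals $s$ and $t$, starts empty and receives $m$ edges with integer capacities in $[1,U]$. After each insertion we must hold a feasible $s$–$t$ flow of value at least $1-\varepsilon$ times the maximum. We assume $m,U,1/\varepsilon\le n^{O(1)}$. An *adaptive adversary* chooses each edge after seeing all previous outputs, but does not see the algorithm's internal state.

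### Previous results

| Reference | Graphs | Total time |
|---|---|---|
| van den Brand, Liu, Sidford [BLS23] | directed, capacitated | $m\,n^{1/2+o(1)}\varepsilon^{-1}$ |
| van den Brand et al. [BCK+24] | undirected, capacitated | $m\,n^{o(1)}\varepsilon^{-3}$ |
| Chen, Kyng, Liu, Meierhans, Probst Gutenberg [CKLMP24] | directed, capacitated | $m\varepsilon^{-1}e^{O(\log^{167/168}m\,\log\log m)}$ |
| Kyng, Meierhans, Probst Gutenberg, Sulser [KMPS26], run at geometrically spaced thresholds | directed, capacitated | $m\varepsilon^{-1}e^{O(\log^{20/21}m\,\log\log m)}$ |
| Goranci, Henzinger, Räcke, Sricharan [GHRS25] | undirected, unit capacities, final flow value $F^*$ | $\tilde O(m+nF^*/\varepsilon)$ |
| Kravchenko, Probst Gutenberg [KP26]; see [GKPZZ26] for all-pairs values | undirected, capacitated | $\tilde O(n^2)\cdot\varepsilon^{-O(1)}$ |
| **This paper** | undirected, capacitated | $m\varepsilon^{-3}\log^{O(1)}n$ |

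The authors of [GHRS25] ask whether incremental $(1-\varepsilon)$-approximate maximum flow admits polylogarithmic update time. Their result and that of [KP26] answer this for dense undirected graphs. We answer it for all undirected graphs.

### New results

**Theorem 1.** There is a randomized algorithm that explicitly maintains a $(1-\varepsilon)$-approximate maximum $s$–$t$ flow in a capacitated undirected graph under edge insertions, in amortized time $\varepsilon^{-3}\log^{O(1)}n$ per insertion. The flow is always feasible. The approximation and time bounds hold with high probability against an adaptive adversary.

This replaces the factor $n^{o(1)}$ in the main theorem of [BCK+24] by a polylogarithm. It improves the bound of [KMPS26] on undirected graphs for all $\varepsilon\ge\exp(-\log^{0.95}n)$. For $\varepsilon\ge1/\log^{O(1)}n$ it is optimal up to polylogarithmic factors.

The algorithms of [CKLMP24, KMPS26] keep three advantages: they are deterministic, handle directed graphs, and depend more mildly on $\varepsilon$. Our exponent of $\log n$ is large and not optimized. As in the static algorithms we use, arithmetic on real numbers (including $\exp$ and $\log$) has unit cost, and we do not give a rounding analysis. All capacities that arise are integers of $O(\log^2 n)$ bits.

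We prove a more general statement. A *gain graph* is a multigraph, possibly with loops, in which each edge $e$ has an orientation, an integer weight $w_e\ge1$, and a real gain $g_e$. A circulation $c$ is *feasible* if $|c_e|\le w_e$ for all $e$. Define
$$\operatorname{val}(G)=\max\{\langle g,c\rangle : c\text{ is a feasible circulation}\}.$$

**Theorem 2.** Let $N$ be given and $1/N\le\varepsilon<1$. Suppose a gain graph receives $m\le N$ edges with weights at most $N$ and integer gains in $[-N,N]$. One can explicitly maintain a feasible circulation of gain at least $(1-\varepsilon)\operatorname{val}(G)$ in total time $m\varepsilon^{-3}\log^{O(1)}N$. Feasibility always holds. The other guarantees hold with high probability against an adaptive adversary.

### The idea

The algorithm works in phases. At the start of a phase it optimizes a smoothed objective statically. It then leaves its solution unchanged until the new edges allow significant progress. Detecting that moment is again a problem of estimating $\operatorname{val}$ in a growing gain graph. An estimate within a factor $\beta$ suffices, at the price of $\operatorname{poly}(\beta,\log n,1/\varepsilon)$ phases.

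We shrink the detection problem in two steps.

1. After optimization the old edges have almost no residual gain, so a shallow tree can replace the old graph. Only the root paths of endpoints of new edges matter. A phase with $q$ insertions therefore yields $\tilde O(q)$ edges, however large the old graph is.
2. We compress this stream online to at most $q/2$ insertions, with no deletions, losing a polylogarithmic factor in the estimate.

We solve the compressed problem recursively, to within a factor of 2. The losses do not compound, because every level restores its own accuracy by static optimization. The number of phases does not multiply the recursive work, because the phases partition the insertions. All instances at depth $d$ together receive at most $m/2^d$ edges.

**Credit.** Pausing an optimization method until insertions allow progress comes from [BLS23, BCK+24]. Gradient steps in the $\ell_\infty$ geometry come from [She13, KLOS14]. Restoring accuracy at each level of a recursion follows the static algorithms of [ST04, Pen16]. Root paths in a tree sparsifier were used for incremental flow in [CGHPS20], and insertion-only vertex sparsifiers were used for distances in [FNP23]. Our compression draws on core graphs [Mad10, CKLPPS22], on scaling up a forest and sampling the other edges [KMP10], and on cut counting [Kar99]. The new ingredients are the online compression of gain graphs (Proposition 4) and the recursion built on it (Section 5).

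## 2. Preliminaries

We assume that $N$ exceeds a large constant. The notation $\tilde O$ hides factors $\log^{O(1)}N$. "With high probability" (whp) means with probability at least $1-N^{-a}$ for any desired constant $a$, and $C$ denotes a sufficiently large constant depending on $a$. Put
$$L=\lceil(3\log_2N+4)\log_2N\rceil+1 .$$
All weights in the algorithm will be less than $2^L$.

### Gain graphs

For a *potential* $x\in\mathbb R^V$ and an edge $e=(a,b)$, let $(Bx)_e=x_b-x_a$. A flow $f$ has divergence $B^\top f$, and is a circulation if $B^\top f=0$. We write $d(S)=\sum_{v\in S}d_v$, and $w(\partial S)$ for the weight of the cut $S$.

The *residual* of $e$ under $x$ is $g_e-(Bx)_e$. By linear programming duality,
$$\operatorname{val}(G)=\min_x\operatorname{cost}_G(x),\qquad \operatorname{cost}_G(x)=\sum_e w_e\,|g_e-(Bx)_e| .$$
The gain $g(P)$ of a walk $P$ is the sum of its edge gains, signed by direction of traversal. We write $\operatorname{val}(G,g')$ when the gains are replaced by $g'$. We use the following immediate facts without comment.

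- Adding edges or increasing weights cannot decrease $\operatorname{val}$. A loop contributes exactly $w_e|g_e|$.
- Replacing $g$ by $g-Bx$ does not change the gain of any circulation.
- $|\operatorname{val}(G,g)-\operatorname{val}(G,g')|\le\sum_e w_e|g_e-g'_e|$.
- If every edge of a cycle $Z$ has weight at least $u$, then $\operatorname{val}(G)\ge u\,|g(Z)|$.

### Two cited static results

A family $\mathcal S$ of vertex sets is an *$\alpha$-congestion approximator* if the following holds. Every $d$ with $d(V)=0$ and $|d(S)|\le w(\partial S)$ for all $S\in\mathcal S$ is the divergence of a flow $f$ with $|f|\le\alpha w$. The *congestion* of $f$ is $\max_e|f_e|/w_e$.

**Fact A** (Li, Rao, Wang [LRW25]; see also [RST14, Pen16]). Take a connected graph with $n'$ vertices, $m'$ edges and integer weights in $[1,W]$. In time $m'\log^{O(1)}(n'W)$, with high probability in $n'$, one can compute a laminar $O(\log^{10}(n'W))$-congestion approximator in which each vertex lies in $O(\log(n'W))$ sets.

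**Fact B** (Sherman [She13]). Given such a graph, an $\alpha$-congestion approximator, and $d$ with $d(V)=0$, one can compute a flow of divergence $d$ whose congestion is at most twice the optimum. This takes $\operatorname{poly}(\alpha,\log n')$ iterations. Each costs near-linear time plus a multiplication by the approximator's matrix and by its transpose.

Fix $h=O(\log^2N)$ and $\alpha=O(\log^{20}N)$ with large enough constants. A *hierarchy* of a possibly disconnected graph is a laminar family of nonempty vertex sets such that:

- it contains all singletons;
- its maximal members are the connected components;
- each vertex lies in at most $h$ members.

A hierarchy is *good* if it is an $\alpha$-congestion approximator.

For a graph with $q\le N$ edges, no isolated vertices, and weights below $2^L$, **we can compute in time $\tilde O(q)$ a hierarchy that is good with probability at least $1/2$.** Drop loops and merge parallel edges. If the graph is tiny, pad it with $O(1)$ vertices. Join the components by bridges of weight 1 and apply Fact A. Then intersect the resulting sets with the original components, and add all singletons and components.

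To check this, suppose $d$ satisfies the constraints of the new family, and extend it by zero to the padding. Summing over components shows that $d$ satisfies the constraints of the family from Fact A. Also $d$ sums to zero on each component, so a flow routing it does not use the bridges. If the computation exceeds its time bound or does not yield a hierarchy, we return just the singletons and components.

## 3. A static solver

The next lemma is a multiplicative-weights version of Sherman's method.

**Lemma 3.** Given a gain graph with $q\le N$ edges and weights below $2^L$, one can find a potential $x$ and a feasible circulation $\Delta$ with
$$\langle g,\Delta\rangle\ge\operatorname{cost}(x)/16 .$$
The output is always correct, and the time is $\tilde O(q)$ whp.

*Proof.* Compute a hierarchy $\mathcal S$, and suppose for now that it is good.

Start with a potential $x$ whose residual vanishes on a maximum-weight spanning forest. The residual of any other edge $e$ is the gain of its fundamental cycle, on which $e$ is a lightest edge. Hence $\operatorname{cost}(x)\le q\operatorname{val}(G)$.

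We proceed in rounds. In a round, let $r=g-Bx$ and $D=\operatorname{cost}(x)$. If $D=0$, return $x$ and $\Delta=0$. Otherwise let
$$\mathcal Y=\{0\}\cup\Big\{\pm\frac{16\alpha D}{w(\partial S)}\mathbf 1_S:\ S\in\mathcal S\text{ is not a component}\Big\}.$$
If $|f|\le w$ and $y\in\mathcal Y$, then $|\langle f,By\rangle|\le16\alpha D$.

Run the Hedge algorithm [FS97] with expert set $\mathcal Y$, and let $y_t$ be the mean of its distribution at step $t$. If $\operatorname{cost}(x+y_t)\le D/2$, replace $x$ by $x+y_t$ and start a new round. Otherwise set $(f_t)_e=w_e\operatorname{sign}(r-By_t)_e$, so that
$$\langle f_t,r\rangle-\langle f_t,By_t\rangle>D/2,$$
and give each expert $y$ the reward $\langle f_t,By\rangle$.

With rewards in $[-b,b]$, the average regret of Hedge after $T$ steps is $O(b\sqrt{\log|\mathcal Y|/T})$. It is therefore at most $D/4$ for some $T=O(\alpha^2\log N)$. If the round survives $T$ steps, the average $\bar f$ of the $f_t$ satisfies
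$$D\ \ge\ \langle\bar f,r\rangle\ \ge\ D/4+\max_{y\in\mathcal Y}\langle\bar f,By\rangle .$$
Thus $\langle\bar f,r\rangle\ge D/4$, and $d=B^\top\bar f$ satisfies $|d(S)|\le w(\partial S)/(16\alpha)$ for all $S\in\mathcal S$.

Fact B, applied in each component, gives a flow $f'$ with divergence $d$ and $|f'|\le w/8$. Then $\Delta=(\bar f-f')/2$ is a feasible circulation, and
$$\langle g,\Delta\rangle=\langle r,\Delta\rangle\ge\tfrac12(D/4-D/8)=D/16 .$$

Each earlier round halves the cost, so there are at most $1+\log_2q$ rounds. Finally, the output can be verified in linear time. If verification fails or the time bound is exceeded, restart with a new hierarchy. Each attempt succeeds with probability at least $1/2$. ∎

## 4. Online compression

We identify a stream of edges with the gain graph formed by the edges seen so far. Fix an integer $k\ge2$ and put $\lambda=\lceil Ck\ln N\rceil$.

**Proposition 4.** Let $\sigma>0$ and an integer $W^*<2^L$ be given. There is an online algorithm, the *compressor*, that reads a stream $R$ of at most $5N$ edges of total weight at most $W^*$. It emits a stream $H$ with weights at most $W^*$, and it may raise an *alarm* and stop. After $q$ input edges it has used time $\tilde O(kq)$, and always
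$$|H|\le42Lq/k,\qquad\operatorname{val}(H)\le12k^2\operatorname{val}(R).\tag{1}$$
If the input is fixed in advance, then whp the following hold for all $q$.

- **(a)** If the alarm is raised while processing edge $q$, then $\operatorname{val}(R)\ge\sigma/(12k^2)$.
- **(b)** If edge $q$ has been processed without an alarm and $\operatorname{val}(H)\le2\sigma$, then $\operatorname{val}(R)\le104k\lambda\sigma$.

We first reduce the number of vertices, and then the number of edges.

### 4.1 Permanent paths to few centers

In a growing unweighted graph, call a vertex *anchored* once its component has at least $k$ vertices.

**Lemma 5.** Consider a graph of maximum degree 3 that grows by vertex and edge insertions. In amortized time $\tilde O(k)$ per insertion, we can irrevocably mark vertices as *centers* and assign to each vertex $v$, when it becomes anchored, a permanent simple path $P(v)$ from a center to $v$. When the graph has $n'$ vertices, there are at most $3n'/k$ centers, and every edge lies on at most $k^2$ of the paths.

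*Proof.* Newly anchored vertices are found by searches, truncated at $k$ vertices, from the endpoints of each new edge. We keep a counter at each vertex. We also keep a family of disjoint *reserved* sets, each connected, of size $k$, and containing a center.

Process the newly anchored vertices $v$ one at a time:

1. Find a connected set $A\ni v$ of $k$ vertices. If $A$ meets no reserved set, reserve it and mark $v$ as a center.
2. Now $A$ meets some reserved set $A'$. Let $P(v)$ be a shortest path inside $A\cup A'$ from the set of centers to $v$. It has at most $2k$ vertices, and only its first vertex is a center.
3. Increment the counters of all vertices of $P(v)$. Mark as a center every vertex whose counter reaches $k^2$.

Step 1 creates at most $n'/k$ centers. The counters sum to at most $2kn'$, so step 3 creates at most $2n'/k$. Once an edge lies on $k^2$ paths, both its endpoints are centers, and no later path uses it. ∎

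### 4.2 Vertex reduction

**Lemma 6.** A deterministic online algorithm transforms $R$ into a stream $J$ whose weights are powers of two, each at most $W^*$. After $q$ input edges it has used time $\tilde O(kq)$, and:

1. $\operatorname{val}(R)/(8k)\le\operatorname{val}(J)\le12k^2\operatorname{val}(R)$.
2. $J$ has at most $5Lq$ non-loop edges, and none if $q<k/2$. The non-loop edges of any one weight have at most $12q/k$ distinct endpoints.

*Proof.* **Degree reduction.** Attach each arriving edge to fresh copies of its two endpoints. Link each fresh copy to the previous copy of the same vertex, if there is one, by an edge of weight $W^*$ and gain 0. The resulting graph $K$ has no loops, maximum degree 3, $2q$ vertices, and at most $3q$ edges.

Contracting the links maps feasible circulations of $K$ to feasible circulations of $R$. Conversely, a feasible circulation of $R$ extends to $K$, because the flow required on a link is at most the total weight of $R$. Both maps preserve gain, so $\operatorname{val}(K)=\operatorname{val}(R)$.

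**Construction.** For $0\le i\le L$, let $K_i$ consist of all vertices of $K$ and the edges of weight at least $2^i$. Thus $K=K_0\supseteq\dots\supseteq K_L$, and $K_L$ has no edges. Run Lemma 5 on each $K_i$. Call its anchored vertices *$i$-anchored* and its paths $P_i(v)$. Also maintain a greedy spanning forest $F_i$ of $K_i$, which accepts an arriving edge exactly when it joins two trees.

To *emit a walk at level $i$* means to add to $J$ an edge from the walk's first vertex to its last, with weight $2^i$ and with the gain of the walk. We emit the following walks at level $i$ as soon as they are defined.

- **Type 1.** The walk $P_i(a)\,e\,P_i(b)^{-1}$, for each edge $e=(a,b)$ of $K_i$ whose endpoints are $i$-anchored.
- **Type 2.** The walk $P_i(v)\,P_{i+1}(v)^{-1}$, for each $(i+1)$-anchored vertex $v$.
- **Type 3.** The fundamental cycle in $F_i$ of each edge that, on arrival, closes a cycle in a component of $K_i$ with fewer than $k$ vertices. This gives a loop.

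Each level has at most $3q$ edges of type 1 and $2q$ of type 2. Their endpoints are centers of $K_i$ or $K_{i+1}$, and there are at most $12q/k$ of these. No vertex is anchored while $2q<k$. This proves item 2, and the time bound follows from Lemma 5.

**Upper bound in item 1.** Under any potential $x$ on $K$, the residual of an edge of $J$ is the signed sum of the residuals along its walk. So it suffices to show that the walks through an edge $e$ of $K$, counted with multiplicity, have total weight at most $12k^2w_e$.

Fix $i$ with $2^i\le w_e$. The edge $e$ lies on at most $k^2$ paths $P_i(v)$. Each such path is used by at most three walks of type 1 and two of type 2, all of weight at most $2^i$. In addition, $e$ is the middle edge of at most one type 1 walk at level $i$. It lies on at most $3k/2$ type 3 cycles at level $i$, because the edges defining those cycles all lie in one component with fewer than $k$ vertices when the last of them arrives. The total is at most
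$$\sum_{i:\,2^i\le w_e}2^i\,(5k^2+1+3k/2)\le12k^2w_e .$$

**Lower bound in item 1.** Let $y$ be a potential for $J$, extended arbitrarily to all vertices of $K$. Let $A_1,A_2,A_3$ be the costs under $y$ of the edges of the three types. We construct $x$ with $\operatorname{cost}_K(x)\le8k(A_1+A_2+A_3)$.

For an $i$-anchored vertex $v$, put
$$X_i(v)=y(\text{first vertex of }P_i(v))+g(P_i(v)).$$
The type 1 edge for $(i,e)$ has residual $g_e-(BX_i)_e$. The type 2 edge for $(i,v)$ has residual $X_i(v)-X_{i+1}(v)$.

Let $\ell(v)$ be the largest $i$ for which $v$ is $i$-anchored, or $-1$ if there is none. The *block* of $v$ is its component in $K_{\ell(v)+1}$, which has fewer than $k$ vertices. All vertices of this block lie in the same component of $K_i$ for each $i\le\ell(v)+1$. They therefore have the same value of $\ell$, and the blocks partition the vertices.

In each block, with value $\ell$, choose a root and a maximum-weight spanning tree $T$ of that component of $K_{\ell+1}$. Define $x$ on the block so that its residual vanishes on $T$ and, if $\ell\ge0$, so that $x=X_\ell$ at the root. If $\ell\ge0$, each vertex $v$ of the block satisfies
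$$2^\ell|x(v)-X_\ell(v)|\le\sum_{e\in T}2^\ell\,|g_e-(BX_\ell)_e|.\tag{2}$$
The right side is a sum of type 1 costs, and different blocks use different edges.

For $\ell(v)\ge0$ define
$$\delta(v)=2^{\ell(v)}|x(v)-X_{\ell(v)}(v)|+\sum_{0\le i<\ell(v)}2^i|X_i(v)-X_{i+1}(v)| .$$
By (2), $\sum_v\delta(v)\le kA_1+A_2$. By the triangle inequality, $2^j|x(v)-X_j(v)|\le\delta(v)$ whenever $0\le j\le\ell(v)$.

Now take an edge $e=(a,b)$ of $K$ with $2^j\le w_e<2^{j+1}$, and let $r_e=g_e-(Bx)_e$.

*Case 1: $a$ and $b$ are $j$-anchored.* Then
$$2^j|r_e|\le2^j|g_e-(BX_j)_e|+\delta(a)+\delta(b).$$
Since degrees are at most 3, the sum over all such edges is at most $A_1+3(kA_1+A_2)$.

*Case 2: $e$ lies in a component $Q$ of $K_j$ with fewer than $k$ vertices.* Then $j\ge\ell(a)+1$, so $e$ is an edge of a block. If $e$ belongs to the block's tree $T$, then $r_e=0$. Otherwise $r_e$ is the gain of the fundamental cycle $Z$ of $e$ in $T$. Since $T$ has maximum weight, $Z$ lies in $K_j$, and hence in $Q$.

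The cycle $Z$ is a signed sum of distinct fundamental cycles of $F_j$ inside $Q$. Each of these was emitted as type 3, because components only grow. So $2^j|r_e|$ is at most the cost of the level-$j$ loops of type 3 coming from $Q$. As $Q$ has at most $3k/2$ edges, the sum over all edges in this case is at most $(3k/2)A_3$.

Combining the cases,
$$\operatorname{cost}_K(x)\le2\big((3k+1)A_1+3A_2+\tfrac32kA_3\big)\le8k\operatorname{cost}_J(y).\qquad∎$$

### 4.3 Edge reduction: proof of Proposition 4

The compressor produces $J$ by Lemma 6. For each $i$ it maintains a greedy spanning forest $Q_i$ of the edges of $J$ of weight $2^i$. It handles an edge $e$ of weight $2^i$ as follows.

- If $e$ is a loop, add $w_e|g_e|$ to a running sum, shared by all weights. Raise the alarm if the sum exceeds $\sigma$.
- If $e$ joins two trees of $Q_i$, add it to $Q_i$ and emit it.
- Otherwise $e$ closes a cycle $Z_e$ with $Q_i$. Raise the alarm if $2^i|g(Z_e)|>\sigma$. If not, emit $e$ with probability $1/k$, independently.

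Emitted edges keep their weights and gains. If an emission would make $|H|>42Lq/k$, we raise the alarm instead. The gains $g(Z_e)$ are computed by union–find with potential offsets. The time bound follows, and (1) holds because $H\subseteq J$.

Now fix the input. Then $J$ and the forests are deterministic. Let $E'$ be the set of non-loop edges outside the forests. For $e\in E'$ let $\xi_e\in\{0,1\}$ be its sampling coin, which we regard as drawn in advance. We prove (a) and (b) whp for a fixed $q$, and then take a union bound over $q\le5N$.

**Proof of (a).** A loop alarm or cycle alarm shows $\operatorname{val}(J)>\sigma$, and Lemma 6 gives the claim. It remains to show that the size alarm is unlikely.

Nothing is emitted if $q<k/2$. Otherwise the forests contain at most $12Lq/k$ edges, and the expected number of sampled edges is at most $5Lq/k$. By the Chernoff bound, that number exceeds $30Lq/k$ with probability at most $2^{-30Lq/k}\le2^{-15L}$.

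**Proof of (b).** We may assume that the loop sum and all the quantities $2^i|g(Z_e)|$ are at most $\sigma$, since otherwise an alarm is certain. Let $J^+$ be $J$ with its loops removed and all forest weights multiplied by $\lambda$. Write $w^+$ for its weights and $\nu=\operatorname{val}(J^+)$. Then $\operatorname{val}(J)\le\sigma+\nu$. We claim that
$$\text{if }\nu\ge\lambda\sigma,\text{ then whp }\operatorname{val}(H)\ge\nu/(6\lambda).\tag{3}$$
Given (3), the assumption $\operatorname{val}(H)\le2\sigma$ implies $\nu\le12\lambda\sigma$. Then $\operatorname{val}(R)\le8k\cdot13\lambda\sigma$, which is (b).

To prove (3), fix an optimal circulation $c$ of $J^+$, and let $r$ be the residual of an optimal potential. Both are independent of the coins. By complementary slackness, $r_ec_e=w^+_e|r_e|$ for every $e$, and these terms sum to $\nu$. For $e\in E'$ of weight $2^i$ we have $r(Z_e)=g(Z_e)$, so
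$$w_e|r_e|\le2^i|g(Z_e)|+2^i\sum_{e'\in Q_i}|r_{e'}|\le\sigma+\nu/\lambda\le2\nu/\lambda.\tag{4}$$

Define $(\tilde w_e,\tilde c_e)=(w^+_e,c_e)$ on forest edges, and $(\tilde w_e,\tilde c_e)=k\xi_e\,(w_e,c_e)$ on $E'$. Then $|\tilde c|\le\tilde w\le\lambda w$, and $\tilde w$ is supported on $H$.

We use Bernstein's inequality in the following form. If $|a_e|\le b$ for all $e$ and $\sum_e|a_e|\le3t$, then
$$\Pr\Big[\Big|\sum_{e\in E'}(k\xi_e-1)a_e\Big|>t\Big]\le2\exp\Big(-\frac{3t}{20kb}\Big).\tag{5}$$
Indeed, the variance is at most $3kbt$, and each term has absolute value at most $kb$.

*The gain survives sampling.* Let $\tilde\nu=\sum_e\tilde w_e|r_e|=\langle r,\tilde c\rangle$. By (4), we can apply (5) with $a_e=w_e|r_e|$, $b=2\nu/\lambda$ and $t=\nu/2$. Thus $\tilde\nu\ge\nu/2$ except with probability $2e^{-3\lambda/(80k)}$.

*The divergence is small.* Let $d=B^\top\tilde c=B^\top(\tilde c-c)$. We show that whp
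$$|d(S)|\le\tilde w(\partial S)/2\quad\text{for every vertex set }S.\tag{6}$$

Fix a weight $2^i$. Suppose $S$ cuts $j$ edges of $Q_i$, and $D$ edges of $E'$ of weight $2^i$. The restriction of $B\mathbf 1_S$ to $Q_i$ determines its restriction to all edges of this weight. In particular, $j=0$ implies $D=0$. Since $K$ has at most $10N$ vertices, there are at most $(20N)^j$ such restrictions for each $j\ge1$.

For each restriction, apply (5) with $b=1$ and $t=(D+\lambda j)/3$ to two vectors supported on this weight class:
$$a_e=2^{-i}c_e(B\mathbf 1_S)_e\qquad\text{and}\qquad a_e=|(B\mathbf 1_S)_e| .$$
Except with probability $4e^{-\lambda j/(20k)}$, the class contributes at most $2^it$ in absolute value to $d(S)$. It also contributes at least $2^i(\lambda j+D-t)=2^{i+1}t$ to $\tilde w(\partial S)$. The total failure probability is at most
$$L\sum_{j\ge1}(20N)^j\cdot4e^{-\lambda j/(20k)}=N^{-\Omega(C)} .$$
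Summing the contributions of all weight classes gives (6).

*Repairing the flow.* By (6) and the max-flow min-cut theorem, there is a flow $f$ with divergence $d$ and $|f|\le\tilde w/2$. Then $\frac{2}{3\lambda}(\tilde c-f)$ is a feasible circulation in $H$. Its gain is
$$\frac{2}{3\lambda}\langle r,\tilde c-f\rangle\ge\frac{2}{3\lambda}\cdot\frac{\tilde\nu}{2}\ge\frac{\nu}{6\lambda}.$$
This proves (3) and the proposition. ∎

## 5. The recursive algorithm

From now on, $k=84L(2h+1)$. Thus $k$, $\lambda$ and $\alpha$ are all $\log^{O(1)}N$.

We define a procedure $\mathrm{Track}(\tau,\varepsilon)$, for $\tau>0$ and $1/(2N)\le\varepsilon\le1$. An instance of it is called a *tracker*. It reads a growing gain graph $G$, maintains a feasible circulation $\bar c$ of gain $\gamma$, and may halt.

**Proposition 7.** Suppose $\mathrm{Track}(\tau,\varepsilon)$ receives $q\le N$ edges of weight at most $N$. It halts only if $\operatorname{val}(G)\ge\tau$. Against an adaptive adversary, whp:

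- after each edge that it processes without halting, $\gamma<\tau$ and $\operatorname{val}(G)\le\gamma+\varepsilon\tau$;
- its total time, including all recursion, is $\tilde O(q\varepsilon^{-3})$.

### 5.1 Description

Set
$$p=\Big\lceil\frac{8\ln N}{\varepsilon}\Big\rceil,\qquad\sigma=\frac{\varepsilon\tau}{208k\lambda},\qquad\theta=\frac{\sigma}{36k^2\alpha},\qquad\eta=\frac{\theta}{64p\tau}.$$
Note that $N^{1/p}\le1+\varepsilon/4$. The function $\Psi(z)=\frac12\|z\|_p^2$, in dimension at most $N$, has the standard properties
$$\langle\nabla\Psi(z),z\rangle=\|z\|_p^2,\qquad\|\nabla\Psi(z)\|_1\le N^{1/p}\|z\|_p,\tag{7}$$
$$\Psi(z+u)\le\Psi(z)+\langle\nabla\Psi(z),u\rangle+\tfrac{p-1}2\|u\|_p^2.\tag{8}$$
They follow from $\nabla\Psi(z)_e=\operatorname{sign}(z_e)|z_e|^{p-1}\|z\|_p^{2-p}$, one more differentiation, and Hölder's inequality.

The tracker stores a circulation $c$, not necessarily feasible. Each new edge gets $c_e=0$. Write $z_e=c_e/w_e$, and define
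$$\Phi(c)=\langle g,c\rangle-\tau\Psi(z),\qquad\hat g_e=\frac{\partial\Phi}{\partial c_e}=g_e-\frac{\tau\,\nabla\Psi(z)_e}{w_e}.$$
The output is $\bar c=c/\|z\|_\infty$, or $0$ if $c=0$. It is always feasible, and $\gamma=\langle g,\bar c\rangle$. An insertion changes neither $\Phi$, nor $\gamma$, nor $\hat g$ on existing edges, and the new edge has $\hat g_e=g_e$.

The top tracker has depth 0. Put $W_d=N^{3d+1}$. A tracker at depth $d$ starts with the empty graph and runs as follows.

1. **Optimize.** If $\gamma\ge\tau$, halt. Otherwise apply Lemma 3 to $(G,\hat g)$, obtaining $x$ and $\Delta$. If $x$ has cost greater than $\theta$ in $(G,\hat g)$, perform the *ascent step* $c\leftarrow c+\eta\Delta$ and repeat step 1. Otherwise go to step 2.

2. **Start a phase.** Let $G_0$ be the current graph. Keep $x$, extended by zero to future vertices. Compute a hierarchy $\mathcal S$ of $G_0$ with fresh randomness. View it as a rooted forest whose nodes are the members of $\mathcal S$, identifying $\{v\}$ with $v$. The edge from a set $S$ to its parent has weight $w_{G_0}(\partial S)$ and gain 0.

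   Start a fresh compressor with parameters $\sigma$ and $W^*=W_{d+1}$. Its output $H$ is fed to a fresh *child* $\mathrm{Track}(\sigma,1)$ at depth $d+1$. The child is created only when the first edge of $H$ appears.

3. **Process insertions.** When an edge $e$ arrives, add it to $G$. For each endpoint of $e$ in $G_0$, append to the compressor's input $R$ those edges of its root path that are not yet in $R$. Then append $e$, with weight $w_e$ and gain $g_e-(Bx)_e$.

   If the compressor raises its alarm or the child halts, the phase *ends*. Discard the compressor, the child and all its descendants, and go to step 1.

A tracker halts only when it holds a feasible circulation of gain at least $\tau$. This proves the first assertion of Proposition 7, at every depth.

### 5.2 Deterministic properties

**Lemma 8 (sizes).** If the top tracker receives $q$ edges, then all trackers ever created at depth $d$ together receive at most $q/2^d$ edges. These edges have weight at most $W_d$. Every compressor's input meets the size and weight conditions of Proposition 4.

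*Proof.* We use induction on $d$. A tracker at depth $d\ge1$ exists only if it receives an edge, so $d\le\log_2N$ and $W_{d+1}<2^L$.

The graph $G_0$ has at most $2N$ vertices, so its hierarchy has at most $4N$ members. Thus $R$ has at most $5N$ edges. Each has weight at most $NW_d$, so the total weight is at most $5N^2W_d\le W_{d+1}$.

A phase that receives $q'$ edges appends at most $(2h+1)q'$ edges to $R$. By (1), its child receives at most $42L(2h+1)q'/k=q'/2$ edges, each of weight at most $W_{d+1}$. Every edge received by a tracker belongs to exactly one of its phases. Summing over phases completes the induction. ∎

**Lemma 9 (ascent steps).** A tracker performs at most $P=1+1024\,p\,(\tau/\theta)^2=\tilde O(\varepsilon^{-3})$ ascent steps.

*Proof.* In an ascent step, $\langle\hat g,\Delta\rangle\ge\theta/16$ and $\|\Delta/w\|_p\le2$. By (8), $\Phi$ increases by at least
$$\frac{\eta\theta}{16}-2p\tau\eta^2=\frac{\theta^2}{2048\,p\tau}.$$
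Initially $\Phi=0$, and insertions do not change it. Just before any ascent step we have $\gamma<\tau$, so
$$\Phi=\gamma\|z\|_\infty-\tfrac\tau2\|z\|_p^2\le\tau\|z\|_\infty-\tfrac\tau2\|z\|_\infty^2\le\tau/2.\qquad∎$$

**Lemma 10 (the stream $R$ measures possible progress).** During a phase, let $R$ include everything that step 3 prescribes for the insertions so far. Then
$$\operatorname{val}(G,\hat g)\le\operatorname{val}(R)+\theta .$$
If the hierarchy is good, then also
$$\operatorname{val}(G,\hat g)\ge\operatorname{val}(R)/\alpha-\theta .$$

*Proof.* Let $G^\circ$ be $G$ with gain 0 on $G_0$ and gain $g_e-(Bx)_e$ on each new edge $e$. These gains agree with $\hat g-Bx$ on the new edges. On $G_0$, their weighted $\ell_1$ distance from $\hat g-Bx$ is at most $\theta$, by the stopping rule in step 1. Hence
$$|\operatorname{val}(G,\hat g)-\operatorname{val}(G^\circ)|\le\theta .$$

Let $f$ be a flow on the new edges with $|f|\le w$, and suppose $d=-B^\top f$ vanishes outside the vertices of $G_0$. Every feasible circulation of $G^\circ$ or of $R$ restricts to such an $f$. In both graphs its gain is the same function of $f$.

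The flow $f$ extends to a feasible circulation of $G^\circ$ exactly when $d$ can be routed in $G_0$ with congestion at most 1. It extends to a feasible circulation of $R$ exactly when
$$|d(S)|\le w_{G_0}(\partial S)\quad\text{for all }S\in\mathcal S.$$
Indeed, $d$ must sum to zero on each component, and the forest edge above $S$ must carry $|d(S)|$. If that edge is absent from $R$, then $S$ contains no endpoint of a new edge, so $d(S)=0$.

The first condition implies the second, so $\operatorname{val}(G^\circ)\le\operatorname{val}(R)$. If $\mathcal S$ is good, the second condition for $f$ implies the first for $f/\alpha$, so $\operatorname{val}(G^\circ)\ge\operatorname{val}(R)/\alpha$. ∎

### 5.3 Adaptivity

**Lemma 11.** Against an adaptive adversary, whp every compressor at every depth satisfies (a) and (b) of Proposition 4 throughout its lifetime.

*Proof.* Consider the moment when a compressor is created. Condition on the history so far, on the adversary's random bits, and on all random bits of the compressors in the currently active ancestor phases. The new compressor's coins are independent of all of this.

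While the current top-level phase lasts, the output $\bar c$ does not change, except that new edges receive zero. The conditioning therefore fixes the sequence of edges that the adversary would insert if this phase never ended.

Each active phase has already fixed its potential and hierarchy. It turns its input into its child's input using only these and its compressor's coins. Its descendants can affect it only by ending it. Passing the adversary's sequence down the chain of active phases thus gives one fixed stream, and the new compressor's actual input is a prefix of that stream. Proposition 4 applies to all prefixes at once.

By Lemma 8, all trackers together receive at most $2N$ edges. So there are at most $2N+1$ trackers. Every phase that ends has received an edge, so there are at most $4N+1$ phases. A union bound over compressors, in order of creation, finishes the proof. ∎

### 5.4 Proof of Proposition 7

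Assume that the event of Lemma 11 holds.

**Approximation.** We prove the guarantee for all trackers, by induction from the deepest level upward. Consider a tracker that has processed an edge without halting. It is in some phase, and $\gamma<\tau$ by step 1.

In this phase no alarm has been raised. Either $H$ is empty, or the child $\mathrm{Track}(\sigma,1)$ has not halted, and then $\operatorname{val}(H)\le2\sigma$ by induction. Proposition 4(b) gives $\operatorname{val}(R)\le104k\lambda\sigma=\varepsilon\tau/2$. This also holds if $R$ is empty. By Lemma 10 and (7),
$$\operatorname{val}(G)\le\operatorname{val}(G,\hat g)+\tau\|\nabla\Psi(z)\|_1\le\frac{\varepsilon\tau}2+\theta+\Big(1+\frac\varepsilon4\Big)\tau\|z\|_p.\tag{9}$$

The circulation $c$ is supported on $G_0$, where $x$ has cost at most $\theta$ for the gains $\hat g$. Using (7) again,
$$\langle g,c\rangle=\langle\hat g-Bx,c\rangle+\tau\|z\|_p^2\ge\big(\tau\|z\|_p-\theta\big)\|z\|_\infty .$$
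Thus $\tau\|z\|_p\le\gamma+\theta$, which also holds when $c=0$. Substitute this into (9), and use $\gamma<\tau$ and $\theta\le\varepsilon\tau/12$:
$$\operatorname{val}(G)\le\gamma+\tfrac34\varepsilon\tau+3\theta\le\gamma+\varepsilon\tau .$$

**Number of phases.** Suppose a phase ends. If the child halted, then $\operatorname{val}(H)\ge\sigma$, and (1) gives $\operatorname{val}(R)\ge\sigma/(12k^2)$. If the alarm was raised, Proposition 4(a) gives the same bound. By monotonicity, the bound remains true when $R$ includes all edges prescribed for the last insertion.

If the phase had a good hierarchy, Lemma 10 now gives
$$\operatorname{val}(G,\hat g)\ge\frac{\sigma}{12k^2\alpha}-\theta=2\theta .$$
Every potential then has cost greater than $\theta$, so step 1 performs an ascent step. By Lemma 9, a tracker has at most $P+1$ phases with good hierarchies.

Each hierarchy is good with probability at least $1/2$, conditional on the past. There are at most $4N+1$ phases overall. So whp no tracker has $C\log N$ consecutive phases with bad hierarchies, and every tracker has $O(P\log N)$ phases.

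**Time.** Consider a tracker that receives $q'$ edges, and exclude the work of its descendants. It computes $O(P\log N)$ hierarchies and makes $O(P\log N)$ calls to Lemma 3. There are $N^{O(1)}$ such calls overall, so whp each takes time $\tilde O(q')$. The same bound covers recomputing $\hat g$ and rewriting $\bar c$. Step 3 and the compressors take $\tilde O(q')$ time in total. The tracker therefore uses time $\tilde O(Pq')$.

The top tracker has $P=\tilde O(\varepsilon^{-3})$. Every other tracker has accuracy parameter 1, so its $P$ is $\tilde O(1)$. By Lemma 8, the total time is
$$\tilde O(q\varepsilon^{-3})+\sum_{d\ge1}\tilde O(q/2^d)=\tilde O(q\varepsilon^{-3}).\qquad∎$$

## 6. Proofs of the main theorems

**Proof of Theorem 2.** Run $\mathrm{Track}(\tau,\varepsilon/2)$, starting with $\tau=1$. Whenever it halts, double $\tau$, start a new tracker with fresh randomness, and replay all edges. After each insertion has been fully processed, output the current tracker's circulation. Each tracker sees an input chosen by an adaptive adversary, so Proposition 7 applies.

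Since $\operatorname{val}(G)\le N^3$, only $O(\log N)$ values of $\tau$ are used. The total time is therefore $\tilde O(m\varepsilon^{-3})$. The output satisfies $\gamma\ge\operatorname{val}(G)-\varepsilon\tau/2$.

If $\tau\ge2$, the previous tracker halted, so $\operatorname{val}(G)\ge\tau/2$ and $\gamma\ge(1-\varepsilon)\operatorname{val}(G)$.

Suppose $\tau=1$. The value $\operatorname{val}(G)$ is an integer, by integrality of the circulation polytope. If it is at least 1, the same bound follows. If it is 0, then every feasible circulation has gain 0, because its negative is also feasible. ∎

**Proof of Theorem 1.** Let $\bar m=n^{O(1)}$ bound the number of insertions. First insert an auxiliary edge from $t$ to $s$ with weight $\bar mU$ and gain 1. Give each real edge gain 0 and weight equal to its capacity.

Feasible circulations of this gain graph correspond to feasible $s$–$t$ flows, and the gain of a circulation is the value of the flow. Apply Theorem 2 with $N=n^{O(1)}$ chosen to exceed $n$, $\bar mU+1$ and $1/\varepsilon$. ∎
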